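\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\II}{{\rm II}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The Mullins-Sekerka problem at critical regularity]{The Mullins-Sekerka problem for Reifenberg flat interfaces and in critical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mullins-Sekerka problem in $\R^{n+1}$, $n\geq1$, is well-posed for initial interfaces which are merely Reifenberg flat. They need be neither graphs nor rectifiable. The solutions are analytic for positive times, and they are global if the datum is flat at all scales. We deduce well-posedness for large data in the critical spaces ${\rm BUC}^1(\R^n)$ and $H^{3/2}(\R)$, in the latter without any bound on the slope, and global existence for small data. In contrast, a Lipschitz graph may cease to be a graph instantly.
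\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

The Mullins-Sekerka problem models the coarsening of two phases which are separated by a sharp interface. The interface is driven by the harmonic extension of its own mean curvature. This leads to a nonlocal parabolic evolution of third order which has no comparison principle.

In bounded geometries, classical solutions were constructed in \cite{CHY96,ES98,PS16} and, with boundary contact, in \cite{ARW21}. The unbounded planar case was first treated by Escher, Matioc, and Matioc \cite[Theorem 1.1]{EMM}. They proved that each graph $f_0\in H^s(\R)$, $s\in(3/2,2)$, launches a unique maximal solution $f\in {\rm C}([0,T^+),H^s(\R))$, that $f\in{\rm C}^\infty((0,T^+),H^k(\R))$ for all $k$, and that these solutions form a semiflow on $H^s(\R)$. They also identified ${\rm BUC}^1(\R)$ and $H^{3/2}(\R)$ as critical spaces, which their theorem does not reach. Relaxation to a flat interface is studied in \cite{COW19,OSW,SWW} for global solutions whose existence is assumed.

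More is known for the related Muskat problem with surface tension. It is well-posed in all subcritical $L_2$-Sobolev spaces \cite{Ng20}. In the planar case with equal viscosities, Chen, Hu, and Nguyen \cite{CHN1} reached critical regularity: they treat Lipschitz graphs whose distance in $\dot B^1_{\infty,\infty}$ to a smooth function is small compared to a negative power of the Lipschitz norm. With a viscosity jump they require logarithmically more than ${\rm C}^1$ \cite{CHN2}. Self-similar solutions issuing from small cones are constructed in \cite{WY}. Without surface tension, the space $H^{3/2}(\R)$ was reached by Alazard and Nguyen \cite{AN23}. Finally, Hershkovits \cite{He17} showed that the mean curvature flow can be started from Reifenberg flat sets. His work suggested the class of data considered here.

An \emph{interface} is a nonempty closed set $\G\subset\R^{n+1}$ whose complement is split into two open sets $\Omega^\pm$ with $\p\Omega^\pm=\G$. We let $\rho_\G$ be the signed distance to $\G$, positive in $\Omega^+$, and we set
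\[
d(\G,\tilde\G):=\|\rho_\G-\rho_{\tilde\G}\|_\infty .
\]
If $n\geq2$ we always assume that both phases are large at infinity, in the sense that
\begin{equation}\label{U}
\limsup_{|x|\to\infty}\,\pm\rho_\G(x)/|x|>0 .
\end{equation}
For $n=1$ nothing of this kind is needed, and closed curves are allowed. The equations of motion are
\begin{equation}\label{PB}
\left.
\arraycolsep=1.4pt
\begin{array}{rcll}
\Delta u^\pm(t)&=&0&\quad\text{in $\Omega^\pm(t)$,}\\[1ex]
u^\pm(t)&=&\kappa_{\G(t)}&\quad\text{on $\G(t)$,}\\[1ex]
u^\pm(t)&\in&L_\infty(\Omega^\pm(t)),&\\[1ex]
V(t)&=&-[\p_{\nu_{\G(t)}}u(t)]&\quad\text{on $\G(t)$}
\end{array}
\right\}
\end{equation}
for $t>0$, together with $\G(0)=\G_0$. Here $\nu_\G=\nabla\rho_\G$ is the unit normal, $\kappa_\G=-\Delta\rho_\G$ the mean curvature, $V$ the normal velocity, and $[w]=w^+-w^-$. The system is invariant under rigid motions and under the scaling $\G(t)\mapsto\lambda^{-1}\G(\lambda^3t)$.

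A \emph{classical solution} on $[0,T]$ is a $d$-continuous family of interfaces which solves \eqref{PB} and has the following property: for each $\tau>0$ there is $a>0$ such that $\rho_{\G(t)}(x)$ is smooth in $(t,x)$, with bounded derivatives of all orders, on $\{\tau\le t\le T,\ |\rho_{\G(t)}(x)|<a\}$. The solutions of \cite{EMM} are of this type, because their potentials are $o(|x|)$ and hence bounded by the Phragm\'en-Lindel\"of principle.

Given $p\in\G$ and $\ell>0$, let
\[
\beta_\G(p,\ell):=\min_{|e|=1}\ \sup_{x\in B_\ell(p)}\frac{|\rho_\G(x)-e\cdot(x-p)|}{\ell}.
\]
We call $\G$ \emph{$(\delta,R)$-flat} if $\beta_\G(p,\ell)\le\delta$ for all $p\in\G$ and $0<\ell\le R$. Up to constants this is two-sided Reifenberg flatness. It admits corners of opening close to $\pi$, slow spirals, and snowflakes of Hausdorff dimension larger than $n$. Our main result reads as follows.

\begin{thm}\label{MT1}
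There exist positive constants $\delta_0,c_0,C_0$, depending only on $n$, with the following property. Let $0<\delta\le\delta_0$, $R\in(0,\infty]$, $T:=(c_0R)^3$, and let $\G_0$ be $(\delta,R)$-flat.
\begin{itemize}
\item[(i)] Problem \eqref{PB} has a classical solution on $[0,T]$, and on $[0,\infty)$ if $R=\infty$. It is real-analytic in space and time for $t>0$. Each $\G(t)$ is $(C_0\delta,R/2)$-flat and, with $\II$ denoting the second fundamental form,
\[
d(\G(t),\G_0)\le C_0\delta\, t^{1/3},\qquad \|\II_{\G(t)}\|_\infty\le C_0\delta\, t^{-1/3}.
\]
\item[(ii)] Let $\tilde\G$ be a classical solution with $\tilde\G(0)=\G_0$. If there are $R'>0$ and times $s_k\searrow0$ such that all $\tilde\G(s_k)$ are $(C_0\delta_0,R')$-flat, then $\tilde\G=\G$ on the common interval of existence.
\item[(iii)] If $\tilde\G_0$ is also $(\delta_0,R)$-flat and $\eta:=d(\G_0,\tilde\G_0)$, the corresponding solutions satisfy
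\[
d(\G(t),\tilde\G(t))\le C_0\big(\eta+\eta^{1/2}t^{1/6}\big),\qquad 0\le t\le T.
\]
\end{itemize}
\end{thm}

In particular, every $(\delta_0,\infty)$-flat cone generates a self-similar solution.

We turn to graphs, with $\Omega^+$ lying above the graph. For $f\in{\rm C}(\R^n)$ set
\[
b_f(x,\ell):=\frac1\ell\ \min_{a\text{ affine}}\ \sup_{B_\ell(x)}|f-a| .
\]
The supremum of $b_f$ is equivalent to the Zygmund seminorm, that is, to the seminorm of the largest critical Besov space $\dot B^1_{\infty,\infty}$. It does not control the slope. The graph property is nevertheless preserved.

\begin{thm}\label{MT2}
There is $\delta_1=\delta_1(n)>0$ with the following property. Let $f_0\in{\rm C}(\R^n)$ and $R\in(0,\infty]$ satisfy $b_{f_0}(x,\ell)\le\delta\le\delta_1$ for all $x\in\R^n$ and $\ell\le R$. If $R<\infty$, assume also that $|f_0(x)-f_0(y)|\le MR$ for $|x-y|\le R$. Then Theorem~\ref{MT1} applies to the graph of $f_0$, and $\G(t)$ is the graph of a real-analytic function $f(t)$ with $\|f(t)-f_0\|_\infty\le C\delta t^{1/3}$. This holds for all $t>0$ if $R=\infty$, and for $0<t\le (c(n,M)R)^3$ otherwise.
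\end{thm}

This covers all data in $H^{1+n/2}(\R^n)$. In the two critical spaces singled out in \cite{EMM} we obtain well-posedness in the strong sense.

\begin{thm}\label{MT3}
Let $X={\rm BUC}^1(\R^n)$, $n\geq1$, or $X=H^{3/2}(\R)$. Given $f_0\in X$, there is a unique maximal function $f=f(\,\cdot\,;f_0)\in{\rm C}([0,T^+),X)$ with $f(0)=f_0$ whose graphs form a classical solution to \eqref{PB}. It is real-analytic for $t>0$, and $[(t,f_0)\mapsto f(t;f_0)]$ is a continuous semiflow on $X$. If $\|\nabla f_0\|_\infty$, respectively $\|f_0\|_{\dot H^{3/2}}$, is smaller than a constant depending only on $n$, then $T^+=\infty$. If $X=H^{3/2}(\R)$, then $f\in{\rm C}^\infty((0,T^+),H^k(\R))$ for all $k$.
\end{thm}

The smallness of $b_{f_0}$ in Theorem~\ref{MT2} cannot be replaced by a Lipschitz bound, however large. (For the loss of the graph property under surface diffusion see \cite{EM01}.)

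\begin{prop}\label{P:W}
Let $n=1$. There are $a_1,a_2\in\R$ such that the graph of $a_1x+a_2|x|$ is $(\delta_0,\infty)$-flat and the solution from Theorem~\ref{MT1} is not a graph at any time $t>0$. Moreover, for each $\tau>0$ there is a smooth $f_0$ with $\|f_0'\|_\infty\le|a_1|+|a_2|$ whose solution is not a graph at time $\tau$.
\end{prop}

We do not decide whether interfaces with sharp corners, which are not flat, can be evolved as non-graphical classical solutions.

The proof of Theorem~\ref{MT1} describes $\G(t)$ as a normal graph over a moving reference interface, namely $\G_0$ mollified at the scale $t^{1/3}$. No fixed reference could serve this purpose. In Section~\ref{Sec:2} we solve the elliptic part of \eqref{PB} by the maximum principle and Schauder estimates, which avoids singular integrals on rough sets. In Section~\ref{Sec:3} we invert the linearized problem by freezing coefficients, as is done in \cite{EMM}, but with a partition of unity in space and time whose cells shrink as $t\to0$. A single contraction argument in scale-invariant time-weighted norms, in the spirit of \cite{KL12}, then yields the solution. Analyticity follows from Angenent's parameter trick \cite{An90}. The estimates also hold with spatial weights. In Section~\ref{Sec:4} we use this to show that the solution is flatter where the datum is steeper, which is the key to Theorems~\ref{MT2} and~\ref{MT3}.

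\subsection{Notation}
Throughout the paper
\[
r:=t^{1/3},\qquad |D|:=(-\Delta)^{1/2},\qquad \bA:=2|D|^3 ,
\]
the operators acting on $\R^n$. For noninteger $s$, ${\rm C}^s$ is the Banach space of bounded H\"older functions. Unless stated otherwise, $c$ and $C$ depend only on $n$ and on the number of derivatives involved, while $C_L$ may also depend on a parameter $L$.

We often use the following observation. If $p\in\G$ and $|e|=1$, then
\begin{equation}\label{slab}
B_{2\ell}(p)\cap\{\pm e\cdot(x-p)>\eta\ell\}\subset\Omega^\pm
\quad\Longrightarrow\quad
\sup_{x\in B_\ell(p)}|\rho_\G(x)-e\cdot(x-p)|\le C\eta\ell .
\end{equation}
Indeed, let $x\in B_\ell(p)$ and $\eta\le 1/2$, the other case being trivial. The point of $\G$ nearest to $x$ lies in the slab $\{|e\cdot(x-p)|\le\eta\ell\}$, and the line $x+\R e$ meets $\G$ inside this slab.

\section{Reference interfaces and some boundary value problems}\label{Sec:2}

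In Sections~\ref{Sec:2} and~\ref{Sec:3} we fix a $(\delta,R)$-flat interface $\G_0$ with $R<\infty$ and $\delta$ small. We write $\beta:=\beta_{\G_0}$ and consider only times with $20r\le R$.

\subsection{The reference interfaces}
Let $\vartheta$ be a radial mollifier supported in $B_1(0)$ and $\vartheta_r:=r^{-n-1}\vartheta(\cdot/r)$. We set
\[
\phi(t,\cdot):=\rho_{\G_0}*\vartheta_r,\qquad \Sigma_t:=\{\phi(t,\cdot)=0\},
\]
the phases of $\Sigma_t$ being $\{\pm\phi(t,\cdot)>0\}$.

\begin{lemma}\label{L:chart}
Let $p\in\G_0$ and $\ell\le R$, let $e$ realize the minimum in $\beta(p,\ell)$, and write $x=p+y+ze$ with $y\in e^\perp\cong\R^n$. For all $t$ with $20r\le\ell$ and $\delta\ell\le cr$, the set $\Sigma_t\cap B_{\ell/2}(p)$ is given by $z=\sigma(t,y)$, where $\sigma$ is smooth and
\[
|\p_t^i\nabla^j\sigma|\le C\beta(p,\ell)\,\ell\, r^{-3i-j},\qquad i,j\geq0 .
\]
\end{lemma}
\begin{proof}
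Convolution with $\vartheta_r$ preserves affine functions, so $\phi-z=(\rho_{\G_0}-z)*\vartheta_r$. Hence $\phi-z$ obeys the asserted bounds in $B_{\ell-r}(p)$. In particular $\p_z\phi\geq1/2$ there, and the implicit function theorem gives the claim.
\end{proof}

We refer to these coordinates as the \emph{chart $(p,\ell)$}. Since $|\phi-\rho_{\G_0}|\le r$, the charts $(p,20r)$ cover $\Sigma_t$. They show that $\Sigma_t$ is a smooth interface, that $\rho:=\rho_{\Sigma_t}$ is smooth on $\{|\rho|<3r\}$, and that
\begin{equation}\label{ref}
d(\Sigma_t,\G_0)\le C\delta r,\qquad |\nabla^j\rho|\le C\delta r^{1-j}\quad\text{on $\{|\rho|<3r\}$, $j\geq2$.}
\end{equation}
We write $\nu$, $\kappa_\Sigma$, $V_\Sigma$, and $\Delta_\Sigma$ for the normal, the mean curvature, the normal velocity, and the Laplace-Beltrami operator of $\Sigma_t$.

All norms at time $t$ are taken at the scale $r$. Let $g$ be a function on $\Sigma_t$ and $x\in\Sigma_t$. We write $\Sigma_t$ near $x$ as a graph over its tangent plane, and we let $|g|_{s,x}$ be the ${\rm C}^s$-norm of $g$ on the ball of radius $r$ in that plane, after rescaling this ball to unit size. For functions on $\R^n$ we set $\|w\|_s:=\|w(r\,\cdot)\|_{{\rm C}^s}$.

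Let $\Theta=\Theta(n)\geq4$ be the constant chosen in the proof of Proposition~\ref{P:D} below. Suppose that $p_0\in\G_0$ and that $s_1<\dots<s_J$, with $J\geq0$, satisfy
\[
s_1\geq R,\qquad s_{j+1}\geq\Theta s_j,\qquad \beta(p_0,s_j)\le\delta .
\]
We then call
\[
\mu(x):=\Theta^{3j(x)/4},\qquad j(x):=\#\{j\,:\,s_j\le|x-p_0|\},
\]
a \emph{weight}. A weight varies by at most the factor $\Theta$ on sets of diameter $R$. We set
\[
\|g\|_{s,\mu}:=\sup_{x\in\Sigma_t}|g|_{s,x}/\mu(x),
\]
and we omit $\mu$ if $\mu=1$. Nontrivial weights are needed only for Section~\ref{Sec:4}, and no constant depends on the weight. By Lemma~\ref{L:chart},
\begin{equation}\label{data}
r^2\|V_\Sigma\|_{3/2,\mu}+r\|\kappa_\Sigma\|_{5/2,\mu}\le C\beta_\mu(r),\qquad
\beta_\mu(r):=\sup_{q\in\G_0}\frac{\beta(q,20r)}{\mu(q)}\le\delta .
\end{equation}

\subsection{The solvability of the boundary value problems}
The maximum principle holds for bounded functions in each phase of an interface. To see this, let $v\geq0$ be bounded and subharmonic in $\R^{n+1}$, and suppose that $v$ vanishes in one phase. If $n=1$, then $v=0$ by Liouville's theorem. If $n\geq2$, the mean value inequality on large balls and \eqref{U} give $\sup v\le\theta\sup v$ with some $\theta<1$, so again $v=0$. In particular $\G(t)$ determines $u^\pm(t)$.

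In this subsection $t$ is fixed and $\Sigma:=\Sigma_t$. After scaling we may assume that $r=1$. Let $Z$ be the space of continuous functions on $\R^{n+1}$ which belong to ${\rm C}^{5/2}$ in each phase of $\Sigma$. Let $Y$ be the space of functions which belong to ${\rm C}^{1/2}$ in each phase and vanish where $|\rho|\geq1$. The weighted norms in $Y$ and $Z$ are defined as above, by means of unit balls in $\R^{n+1}$.

\begin{prop}\label{P:D}
Given $F\in Y$ and $\varphi\in{\rm C}^{5/2}(\Sigma)$, there is a unique $v\in Z$ with $\Delta v=F$ in $\R^{n+1}\setminus\Sigma$ and $v=\varphi$ on $\Sigma$. For each weight,
\[
\|v\|_{Z,\mu}\le C\big(\|F\|_{Y,\mu}+\|\varphi\|_{5/2,\mu}\big).
\]
\end{prop}
\begin{proof}
The function $\psi:=1-(1-|\rho|/2)_+^2$ is of class ${\rm C}^{1,1}$ in each phase. By \eqref{ref}, $\Delta\psi\le-1/4$ where $0<|\rho|<2$, and $\psi=1$ where $|\rho|\geq2$. Using $\psi$ as a barrier and exhausting the phases by bounded domains, we obtain a solution with
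\begin{equation}\label{sup}
\|v\|_\infty\le\|\varphi\|_\infty+4\|F\|_\infty .
\end{equation}
It is the only bounded one. In view of the local Schauder estimates \cite[Chapter 6]{GT}, it remains to show that $|F|,|\varphi|\le\mu$ implies $|v|\le C\mu$.

We first prove a decay estimate. Let $s$ be one of the $s_j$. Let $w$ be continuous in $B_{s/2}(p_0)$, harmonic off $\Sigma$, and zero on $\Sigma$. By \eqref{ref} and $\beta(p_0,s)\le\delta$, the subharmonic function $|w|{\bf 1}_{\{\rho>0\}}$ vanishes on $\{e\cdot(x-p_0)<-C\delta s\}$ for some unit vector $e$. We compare it with the harmonic measure of the spherical part of a half-ball of radius $s/4$ resting on the boundary of this half-space. Arguing in the same way in the other phase, we get
\[
\sup_{B_{s/\Theta}(p_0)}|w|\le C(\Theta^{-1}+\delta)\sup_{B_{s/2}(p_0)}|w|\le\Theta^{-7/8}\sup_{B_{s/2}(p_0)}|w|,
\]
provided that $\Theta$ is large and $\delta\le\Theta^{-1}$. This fixes $\Theta$.

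Set $s_0:=0$ and $s_{J+1}:=\infty$. We split the data by a smooth partition of unity whose $j$th member is supported in $\{s_j/2\le|x-p_0|<s_{j+1}\}$, $0\le j\le J$. By \eqref{sup}, the corresponding solutions satisfy $|v_j|\le5\Theta^{3j/4}$. If $j(x)=i$ and $j\geq i+2$, we may apply the decay estimate with $s=s_j,\dots,s_{i+2}$, so that
\[
|v_j(x)|\le 5\,\Theta^{3j/4}\,\Theta^{-7(j-i-1)/8}.
\]
Summation over $j$ yields $|v(x)|\le C\Theta^{3i/4}=C\mu(x)$.
\end{proof}

Given $h\in{\rm C}^{9/2}(\Sigma)$ with $\|h\|_{9/2}<c$, let $\G_h:=\{x+h(x)\nu(x)\,:\,x\in\Sigma\}$. We choose $\chi\in{\rm C}_0^\infty((-1,1))$ equal to $1$ near $0$ and use the Hanzawa diffeomorphism
\[
\Xi_h(x):=x+\chi(\rho(x))\,(h\nu)\big(x-\rho(x)\nabla\rho(x)\big),
\]
which maps $\Sigma$ onto $\G_h$. A function $u$ is harmonic off $\G_h$ if and only if $v:=u\circ\Xi_h$ solves $\Delta v=\mathcal B(h)v$ off $\Sigma$. Here $\mathcal B(h)$ is a second order operator whose coefficients are rational functions of $\nabla\Xi_h$ and $\nabla^2\Xi_h$ and vanish where $\Xi_h$ is the identity. Thus $\mathcal B$ extends holomorphically to complex $h$, and
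\[
\|\mathcal B(h)v\|_{Y,\mu}\le C\|h\|_{9/2}\|v\|_{Z,\mu}.
\]
By Proposition~\ref{P:D} and a Neumann series, the problem $\Delta v=\mathcal B(h)v$, $v|_\Sigma=\varphi$, has a unique solution $v\in Z$, and $v$ depends holomorphically on $h$.

On $\Sigma$, the vector $N_h:=(\nabla\Xi_h)^{-\top}\nu$ is normal to $\G_h$ and satisfies $N_h\cdot\nu=1$. The tangential derivatives of $v$ do not jump, hence $[\nabla u]\circ\Xi_h=[\p_\nu v]N_h$. We define
\[
G(h)\varphi:=-(N_h\cdot N_h)[\p_\nu v]=-N_h\cdot\big([\nabla u]\circ\Xi_h\big).
\]
Then $G$ is a bounded holomorphic map from the ball $\{\|h\|_{9/2}<c\}$ to the bounded operators from ${\rm C}^{5/2}(\Sigma)$ to ${\rm C}^{3/2}(\Sigma)$. The Neumann series also shows, still for $r=1$, that
\begin{equation}\label{Gest}
\|G(0)\varphi\|_{3/2,\mu}\le C\|\varphi\|_{5/2,\mu},\qquad
\|(G(h)-G(0))\varphi\|_{3/2,\mu}\le C\|h\|_{9/2}\|\varphi\|_{5/2,\mu}.
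\end{equation}

For a hyperplane we have $G(0)\Delta_\Sigma=-\bA$. The next lemma, which we state for general $t$, is a local version of this identity.

\begin{lemma}\label{L:fr}
Let $L\geq20$ and let $\delta$ be small depending on $L$. Let $x\in\Sigma_t$, and let $(p,\ell)$ be a chart with $\ell\le L^4r$ and $B_{Lr}(x)\subset B_{\ell/2}(p)$. If $h\in{\rm C}^{9/2}(\Sigma_t)$ and $w\in{\rm C}^{9/2}(\R^n)$ agree, in this chart, on $\Sigma_t\cap B_{Lr}(x)$, then
\[
t\,|G(0)\Delta_\Sigma h+\bA w|_{3/2,x}\le(CL^{-1}+C_L\delta)\big(\mu(x)\|h\|_{9/2,\mu}+\|w\|_{9/2}\big).
\]
\end{lemma}
\begin{proof}
Let $r=1$, and let $N$ denote the last factor on the right. Let $u$ be the bounded harmonic extension of $\Delta_\Sigma h$ to both phases, and let $u_0$ be that of $\Delta w$ to the half-spaces $\{\pm z>0\}$. Then $[\p_zu_0]=\bA w$ and $G(0)\Delta_\Sigma h=-(1+|\nabla\sigma|^2)^{1/2}[\p_zu]$. By Proposition~\ref{P:D}, the piecewise ${\rm C}^{5/2}$-norms of $u$ in $B_L(x)$ and of $u_0$ are at most $CN$.

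Consider $v(y,z):=u(y,z+\sigma(y))-u_0(y,z)$ on the two half-balls $B^\pm$ of radius $L/2$ centered at the projection of $x$ to $\{z=0\}$. By Lemma~\ref{L:chart},
\[
|v|\le CN,\qquad\|\Delta v\|_{{\rm C}^{1/2}(B^\pm)}+\|v(\cdot,0)\|_{{\rm C}^{5/2}}\le C_L\delta N .
\]
Let $v_1$ solve $\Delta v_1=\Delta v$ in $B^\pm$ with $v_1(y,z)=v(y,0)$ on $\p B^\pm$. The maximum principle gives $|v_1|\le C_L\delta N$. By the Schauder estimates, the same bound holds for the ${\rm C}^{5/2}$-norm of $v_1$ on the concentric half-balls of radius $2$. The function $v-v_1$ is harmonic, bounded by $CN$, and zero on $\{z=0\}$. By odd reflection, its derivatives of orders $1$, $2$, and $3$ are bounded by $CN/L$ on these smaller half-balls. This gives the required bound for $[\p_zv]$, and the claim follows.
\end{proof}

\section{The evolution problem and the proof of Theorem~\ref{MT1}}\label{Sec:3}

\subsection{The evolution problem}
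Let $T_1:=(c_1R)^3$, with $c_1$ to be fixed in Theorem~\ref{T:L}. We set
\[
\cS:=\{(t,x)\,:\,0<t\le T_1,\ x\in\Sigma_t\},\qquad D_t:=\p_t+V_\Sigma\,\nu\cdot\nabla .
\]
The derivative $D_t$ is tangential to $\cS$. Given $\gamma\in\{1/2,1\}$ and a weight $\mu$, let
\[
\|g\|_{\bF(\gamma,\mu)}:=\sup_t\, r^{3-\gamma}\|g(t)\|_{3/2,\mu},\qquad
\|h\|_{\bE(\gamma,\mu)}:=\sup_t\, r^{-\gamma}\|h(t)\|_{9/2,\mu}+\|D_th\|_{\bF(\gamma,\mu)} .
\]
We let $\bF$ and $\bE$ be the Banach spaces of continuous, respectively continuously differentiable, functions on $\cS$ with the norms corresponding to $(\gamma,\mu)=(1,1)$. These two norms are scale-invariant, and all the other norms are finite on $\bF$ and $\bE$.

Let $\kappa(h)$ be the mean curvature of $\G_h$, pulled back to $\Sigma_t$. The interfaces $\G_{h(t)}$ solve \eqref{PB} if and only if $D_t(x+h\nu)\cdot N_h=G(h)\kappa(h)$. This is the equation
\begin{equation}\label{EP}
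\cL h=\cN(h),
\end{equation}
where
\begin{align*}
\cL h&:=D_th-G(0)\Delta_\Sigma h,\\
\cN(h)&:=-V_\Sigma-h\,D_t\nu\cdot N_h+G(h)\big(\kappa(h)-\Delta_\Sigma h\big)+\big(G(h)-G(0)\big)\Delta_\Sigma h .
\end{align*}
The initial condition is built into the space $\bE$.

\begin{lemma}\label{L:N}
The operator $\cL:\bE\to\bF$ is bounded, and $\cN$ is a bounded holomorphic map from a ball $\{\|h\|_\bE<c\}$ in the complexification of $\bE$ to that of $\bF$. Moreover, if $t$ is fixed and $\|h\|_{9/2},\|\tilde h\|_{9/2}\le\e r$ with $\e\le c$, then
\begin{align}
t\|\cN(h)\|_{3/2,\mu}&\le Cr\beta_\mu(r)+C(\delta+\e)\|h\|_{9/2,\mu},\label{N1}\\
t\|\cN(h)-\cN(\tilde h)\|_{3/2}&\le C(\delta+\e)\|h-\tilde h\|_{9/2}.\label{N2}
\end{align}
\end{lemma}
\begin{proof}
Let $r=1$. The curvature $\kappa(h)$ is an analytic function of $h$, of its first two derivatives, and of $\II_\Sigma$ and $\nabla\II_\Sigma$. Its linearization at $0$ is $\Delta_\Sigma+|\II_\Sigma|^2$. Therefore
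\[
|\kappa(h)-\kappa_\Sigma-\Delta_\Sigma h|_{5/2,x}\le C(\delta+\e)|h|_{9/2,x}.
\]
Also $\|D_t\nu\|_{3/2}\le C\delta$ by Lemma~\ref{L:chart}. Now \eqref{N1} follows from \eqref{data} and \eqref{Gest}.

At a fixed time, $\cN$ is bounded and holomorphic on a ball of fixed radius in ${\rm C}^{9/2}(\Sigma_t)$. Its derivative at the origin,
\[
\cN'(0)h=G(0)\big(|\II_\Sigma|^2h\big)+(G'(0)h)\kappa_\Sigma,
\]
has norm at most $C\delta$. Cauchy's estimates bound $\cN''$ on a smaller ball, and \eqref{N2} follows.

It remains to check that $\cL h$ and $\cN(h)$ are continuous on $\cS$. If $t_k\to t>0$, the solutions to the transformed elliptic problems at the times $t_k$ subconverge locally by the Arzel\`a-Ascoli theorem. The limit solves the problem at time $t$, whose solution is unique. This gives the continuity. Finally, a bounded map into $\bF$ which is holomorphic at each point of $\cS$ is holomorphic.
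\end{proof}

\subsection{The parabolicity property}

\begin{thm}\label{T:L}
There is $c_1=c_1(n)>0$ such that, if $\delta\le c$, then $\cL:\bE\to\bF$ is an isomorphism. Moreover, for $\gamma\in\{1/2,1\}$ and each weight $\mu$,
\begin{equation}\label{Lest}
\|h\|_{\bE(\gamma,\mu)}\le C\|\cL h\|_{\bF(\gamma,\mu)},\qquad h\in\bE .
\end{equation}
\end{thm}
\begin{proof}
Let $L\geq100\sqrt{n+1}$ and $c_1:=L^{-4}$. In this proof $C$ does not depend on $L$. We write $\e$ for any quantity of the form $C/\log L+C_L\delta$. It becomes as small as we wish if we first choose $L$ large and then $\delta$ small.

\medskip\noindent{\em Step 1: The localization family.}
Choose $\zeta\in{\rm C}_0^\infty((-1,1),[0,1])$ with $\sum_{k\in\Z}\zeta^2(\cdot-k)=1$. For $i=(k,j)\in\Z\times\Z^{n+1}$ set $\ell_i:=L^{k+2}$ and
\[
\pi_i(t,x):=\zeta(\log_Lr-k)\prod_{m=1}^{n+1}\zeta(x_m/\ell_i-j_m).
\]
Then $\sum_i\pi_i^2=1$. The function $\pi_i$ is supported in $I_i\times Q_i$, where $I_i:=\{t\,:\,L^{k-1}<r<L^{k+1}\}$ and $Q_i$ is a cube of side $2\ell_i$. For $t\in I_i$ we have $Lr\le\ell_i\le L^3r$. Hence, at each time, a ball of radius $Lr$ meets at most $C$ of the cubes $Q_i$ with $t\in I_i$.

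We discard those $\pi_i$ which vanish on $\cS$. For the others we pick $p_i\in\G_0$ within distance $\ell_i$ of $Q_i$. Since $L\ell_i\le L^4r\le R$ for $t\in I_i\cap(0,T_1]$, the chart $(p_i,L\ell_i)$ is available at these times. It covers the $10\ell_i$-neighborhood of $Q_i$, and on it $\mu$ is comparable to $\mu_i:=\mu(p_i)$. Functions supported in this chart are identified with functions on $(0,T_1]\times\R^n$.

By Lemma~\ref{L:chart}, in the chart $D_t-\p_t$ is a first order spatial operator whose coefficients have $\|\cdot\|_{3/2}$-norm at most $\e r^{-2}$. Furthermore, $t^ar^m|\p_t^a\nabla^m\pi_i|\le\e$ for $1\le a+m\le6$. Lemma~\ref{L:A2} therefore gives
\begin{equation}\label{comm}
t\,\|[\p_t+\bA,\pi_i]w\|_{3/2}\le C\e^{1/2}\|w\|_{9/2}.
\end{equation}
Below, $\bE_0(\gamma)$, $\bF_0(\gamma)$, and $S=(\p_t+\bA)^{-1}$ are as in Lemma~\ref{L:A1}.

\medskip\noindent{\em Step 2: The estimate \eqref{Lest}.}
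Let $h\in\bE$ and $N:=\|h\|_{\bE(\gamma,\mu)}$. Let $\chi_i$ be a spatial cut-off function at the scale $\ell_i$ which equals $1$ within distance $\ell_i$ of $Q_i$ and $0$ beyond distance $2\ell_i$. Then
\[
(\p_t+\bA)(\pi_ih)-\pi_i\cL h=[\p_t+\bA,\pi_i](\chi_ih)+\pi_i(\p_t-D_t)h+\pi_i\big(\bA(\chi_ih)+G(0)\Delta_\Sigma h\big).
\]
By \eqref{comm} and Lemma~\ref{L:fr} with $w=\chi_ih$, the right side has norm at most $C\e^{1/2}\mu_iN$ in $\bF_0(\gamma)$. Lemma~\ref{L:A1} yields
\[
\|\pi_ih\|_{\bE_0(\gamma)}\le C\mu_i\big(\|\cL h\|_{\bF(\gamma,\mu)}+\e^{1/2}N\big).
\]
Since $h=\sum_i\pi_i(\pi_ih)$ and the overlap is bounded, we get $N\le C\|\cL h\|_{\bF(\gamma,\mu)}+C\e^{1/2}N$. As $N$ is finite, \eqref{Lest} follows for small $\e$.

\medskip\noindent{\em Step 3: Surjectivity.}
Given $g\in\bF$, set $w_i:=S(\pi_ig)$ and $Pg:=\sum_i\pi_iw_i$. Then $\|w_i\|_{\bE_0(1)}\le C\|g\|_\bF$, and $P:\bF\to\bE$ is bounded. Fix $(t,x)\in\cS$. Let $\mathcal I$ be the set of the at most $C$ indices for which $t\in I_i$ and $Q_i$ meets $B_{Lr}(x)$. For $i\in\mathcal I$ we have
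\[
(\p_t+\bA)(\pi_iw_i)=\pi_i^2g+[\p_t+\bA,\pi_i]w_i .
\]
Hence \eqref{comm} and Lemma~\ref{L:fr} with $h=w=\pi_iw_i$ give
\[
r^2|\cL(\pi_iw_i)-\pi_i^2g|_{3/2,x}\le C\e^{1/2}\|g\|_\bF .
\]
The function $h':=\sum_{i\notin\mathcal I}\pi_iw_i$ and its derivative $D_th'$ vanish on $B_{Lr}(x)$. Thus Lemma~\ref{L:fr} with $w=0$ gives $r^2|\cL h'|_{3/2,x}\le C\e\|g\|_\bF$. Altogether,
\[
\|\cL Pg-g\|_\bF\le C\e^{1/2}\|g\|_\bF .
\]
For small $\e$ the operator $\cL P$ is invertible, so $\cL$ is onto.
\end{proof}

\subsection{The proof of the main result}

\begin{proof}[Proof of Theorem~\ref{MT1}]
The interfaces $\Sigma_t$ do not depend on $R$, and neither will the solution. It thus suffices to consider $R<\infty$. In Steps 1--3 we assume that $\delta\le\delta_*$, where $\delta_*=\delta_*(n)$ is small. No other constant depends on $\delta_*$.

\medskip\noindent{\em Step 1: Existence.}
By Lemma~\ref{L:N} and Theorem~\ref{T:L}, there is $\e_1=\e_1(n)>0$ such that $\cL^{-1}\cN$ is a contraction of the ball $\{\|h\|_\bE\le\e_1\}$ into itself. Its fixed point satisfies $\|h\|_\bE\le C\delta$, and we set $\G(t):=\G_{h(t)}$. Decreasing $R$, we see that $h$ is also the only solution to \eqref{EP} in the corresponding ball on any shorter time interval. From \eqref{N1} and \eqref{Lest} we obtain, for each weight,
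\begin{equation}\label{West}
\|h\|_{\bE(1/2,\mu)}\le C\sup_{r\le c_1R}r^{1/2}\beta_\mu(r).
\end{equation}

\medskip\noindent{\em Step 2: A description without the reference interfaces.}
Consider a family of interfaces $\hat\G(t)$ which is locally the graph of a ${\rm C}^1$-function of $(t,y)$. We call it \emph{$\e$-regular relative to $\G_0$} if the following holds for each $t$:
\begin{itemize}
\item $d(\hat\G(t),\G_0)\le\e r$;
\item for each $p\in\hat\G(t)$, the set $\hat\G(t)\cap B_r(p)$ is the graph, over a hyperplane through $p$, of a function $g$ with $\|g\|_{9/2}\le\e r$.
\end{itemize}
If $\|\hat h\|_\bE\le\e$, then $\G_{\hat h}$ is $C(\e+\delta)$-regular by Lemma~\ref{L:chart} and the inverse function theorem. The graph property then holds even in the balls $B_{2r}(p)$.

Conversely, let $\hat\G$ be an $\e$-regular solution to \eqref{PB} with $\e$ small. Then $d(\hat\G(t),\Sigma_t)\le C(\e+\delta)r$, so the hyperplanes over which $\hat\G(t)$ and $\Sigma_t$ are local graphs make an angle of at most $C(\e+\delta)$. By the implicit function theorem, $\hat\G(t)=\G_{\hat h(t)}$ with a ${\rm C}^1$-function $\hat h$ such that $\|\hat h(t)\|_{9/2}\le C(\e+\delta)r$. Equation \eqref{EP} bounds $D_t\hat h$, and hence $\|\hat h\|_\bE\le C(\e+\delta)$. By Step 1 there is thus $\e_2=\e_2(n)>0$ such that
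\begin{equation}\label{uniq}
\text{each $\e_2$-regular solution on an interval $(0,T']\subset(0,T_1]$ coincides with $\G$.}
\end{equation}

The solution $\G$ is $C\delta$-regular, which gives the two estimates in (i). It also shows that $\G(t)$ is $(C\delta,R/2)$-flat. For $\ell\le r/2$ this follows from the curvature bound and \eqref{slab}. For $r/2\le\ell\le R/2$ it follows from the flatness of $\G_0$ and $d(\G(t),\G_0)\le C\delta r$.

\medskip\noindent{\em Step 3: Analyticity.}
For $(\lambda,\xi)\in\mathbb C\times\mathbb C^{n+1}$ with $|\lambda-1|+|\xi|<c$, consider the equation
\[
\cL h=\cN(h)+(\lambda-1)G(h)\kappa(h)+\tfrac13r^{-2}\,\xi\cdot N_h .
\]
The new terms are holomorphic maps into $\bF$ whose size and Lipschitz constant are at most $C(|\lambda-1|+|\xi|)$. The contraction argument therefore yields a solution $h_{\lambda,\xi}\in\bE$ which is holomorphic in $(\lambda,\xi)$ and satisfies $\|h_{\lambda,\xi}\|_\bE\le C(\delta+|\lambda-1|+|\xi|)$.

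For real parameters, the family $\hat\G$ defined by $\hat\G(\lambda t):=\G_{h_{\lambda,\xi}(t)}-r\xi$ solves \eqref{PB}. It is $\e_2$-regular if $c$ and $\delta_*$ are small, so $\hat\G=\G$ by \eqref{uniq}. Consequently, for $t\le T_1/4$ and $x\in\Sigma_t$,
\[
x-r\xi+h_{\lambda,\xi}(t,x)\nu(x)\in\G(\lambda t).
\]
Taking $\xi\perp\nu(x)$, we see that the solution is locally the graph of $[(\lambda,\xi)\mapsto h_{\lambda,\xi}(t,x)]$. This function is holomorphic and bounded by $Cr$ on a complex neighborhood of fixed size. Hence $\G$ is real-analytic and, by Cauchy's estimates, a classical solution on $[0,T]$ with $c_0:=c_1/2$. This proves (i) for $\delta\le\delta_*$ with some constant $C_0\geq1$. We choose $\delta_0$ such that $C_0\delta_0\le\delta_*$, decreasing it when $C_0$ is enlarged in Step 5.

\medskip\noindent{\em Step 4: Uniqueness.}
Let $\tilde\G$ be a classical solution and $s>0$. Then $\tilde\G(s)$ is $(\delta_*,R'')$-flat for some $R''>0$. The velocity and the derivatives of the curvature are bounded near the time $s$. Therefore $\tilde\G(s+\cdot)$ is $\e_2$-regular relative to $\tilde\G(s)$ on a short time interval. By \eqref{uniq} it agrees there with the solution that Step 1 produces from $\tilde\G(s)$. It follows by continuity that two classical solutions which agree at a positive time agree at all later times.

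Now let $\tilde\G$ be as in (ii). By what we have just shown, $\tilde\G(s_k+\cdot)$ is the solution from Step 1 with datum $\tilde\G(s_k)$, as long as it exists and up to the time $(c_0R')^3$. It is thus $C\delta_*$-regular relative to $\tilde\G(s_k)$. Given a small $t>0$, choose $k$ with $s_k\le t/2$ and $d(\tilde\G(s_k),\G_0)\le\delta_*r$. We infer that $\tilde\G$ is $C\delta_*$-regular relative to $\G_0$ for small times. Since we may assume that $C\delta_*\le\e_2$, we get $\tilde\G=\G$ for small times by \eqref{uniq}, and then for all times.

\medskip\noindent{\em Step 5: Stability.}
Let $0<\eta<\infty$ and $r_1:=\eta/\delta_0$. For $r\le2r_1$ the estimates in (i) give $d(\G(t),\tilde\G(t))\le C\eta$. For $r\geq r_1$ the family $\tilde\G$ is $C\delta_0$-regular relative to $\G_0$. By Step 2 we have $\tilde\G(t)=\G_{\tilde h(t)}$ at these times, where $\tilde h$ solves \eqref{EP} and $\|\tilde h(t)\|_{9/2}\le C\delta_0r$.

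Let $\theta$ be a smooth function with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. Then $w:=\theta(r/r_1)(h-\tilde h)$ belongs to $\bE$ and
\[
\cL w=\theta(r/r_1)\big(\cN(h)-\cN(\tilde h)\big)+\p_t\big(\theta(r/r_1)\big)(h-\tilde h).
\]
By \eqref{N2} and \eqref{Lest},
\[
\|w\|_{\bE(1/2,1)}\le C\delta_0\|w\|_{\bE(1/2,1)}+C\delta_0r_1^{1/2}.
\]
Hence $d(\G(t),\tilde\G(t))\le C\|w(t)\|_\infty\le C(\eta r)^{1/2}$ for $r\geq2r_1$, which proves (iii).
\end{proof}

\section{Graphs and the critical spaces}\label{Sec:4}

\subsection{A pointwise estimate}
Let $\G_0$ be as in Theorem~\ref{MT1}, $p_0\in\G_0$, and $r_0=t_0^{1/3}\le c_0R$. In the chart $(p_0,20r_0)$, the set $\G(t_0)\cap B_{2r_0}(p_0)$ is the graph of a function $g$. We measure its flatness by
\[
E(t_0,p_0):=\sup\big(r_0^{-1}|g|+|\nabla g|+r_0|\nabla^2g|\big).
\]

\begin{lemma}\label{L:pt}
We have
\[
E(t_0,p_0)\le C\sup_{q\in\G_0,\ r\le r_0}\Big(\frac r{r_0}\Big)^{1/2}\Big(\frac{r_0}{\min\{r_0+|q-p_0|,R\}}\Big)^{3/4}\beta(q,20r).
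\]
If in addition $\beta(p_0,\ell)\le\delta$ for all $\ell\geq R'$, then the minimum may be replaced by $r_0+|q-p_0|$, with a constant depending also on $R'/R$.
\end{lemma}
\begin{proof}
We use \eqref{West} with $R_0:=r_0/c_1$ in place of $R$, so that $T_1=t_0$. As radii $s_j$ we take those of the numbers $\Theta^mR_0$, $0\le m\le J$, which are at most $R$ or, in the second case, at least $R'$. The weight equals $1$ on $B_{10r_0}(p_0)$. As $J\to\infty$, it increases to a function which is bounded from below by a multiple of $(\min\{r_0+|q-p_0|,R\}/r_0)^{3/4}$, respectively of $(1+|q-p_0|/r_0)^{3/4}$. Hence the right side of the claim bounds $r_0^{-1}|h(t_0)|_{9/2,x}$ for $x\in B_{10r_0}(p_0)$. By Lemma~\ref{L:chart} it also bounds the rescaled derivatives of $\sigma$, and the claim follows.
\end{proof}

\subsection{The graph property}
Given $f_0$, we write $b:=b_{f_0}$ and let $a_{x,\ell}$ be an affine function realizing $b(x,\ell)$. We set
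\[
K(x,\ell):=(1+|\nabla a_{x,\ell}|^2)^{1/2}.
\]
Assume that $b\le B$ at all scales $\ell\le R$. If two balls are nested and have comparable radii, the gradients of their affine approximations differ by at most $CB$. Along a chain of such balls we obtain
\begin{equation}\label{slow}
|K(x,\ell)-K(x_0,\ell_0)|\le CB\Lambda,\qquad\Lambda:=1+\log\frac{D^2}{\ell\ell_0},\quad D:=\ell+\ell_0+|x-x_0|,
\end{equation}
whenever $D\le R/2$. As $K\geq1$, the ratio of these two values of $K$ is at most $1+CB\Lambda$.

\begin{proof}[Proof of Theorem~\ref{MT2}]
Let $q=(x,f_0(x))$ and $\ell\le R/2$. Over $B_{2\ell}(x)$, the graph $\G_0$ lies within vertical distance $2\delta\ell$ of the graph of $a_{x,2\ell}$. It thus lies within normal distance $2\delta\ell/K(x,2\ell)$ of this hyperplane. By \eqref{slab},
\begin{equation}\label{betaK}
\beta(q,\ell)\le C\delta/K(x,2\ell).
\end{equation}
The same bound holds for the difference between the vector $e$ realizing $\beta(q,\ell)$ and the upward unit normal of the hyperplane. Condition \eqref{U} follows from flatness if $R=\infty$, and from the at most linear growth of $f_0$ if $R<\infty$. So Theorem~\ref{MT1} applies.

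Fix $t_0$ and $p_0=(x_0,f_0(x_0))$, and set $a:=a_{x_0,40r_0}$ and $K_0:=K(x_0,40r_0)$. We estimate the supremum in Lemma~\ref{L:pt}. If $|q-p_0|\le R/4$, then \eqref{slow} and \eqref{betaK} give
\[
\beta(q,20r)\le\frac{C\delta}{K_0}\Big(1+\log\frac{r_0}r+\log\Big(1+\frac{|q-p_0|}{r_0}\Big)\Big),
\]
and the logarithms are absorbed by the powers in Lemma~\ref{L:pt}. The remaining points $q$ occur only if $R<\infty$, and they contribute at most $C\delta(r_0/R)^{3/4}$. In this case $K_0\le C(1+M+\log(R/r_0))$ by \eqref{slow}, so that $(r_0/R)^{3/4}\le1/K_0$ for $r_0\le c(n,M)R$. We conclude that
\[
E:=E(t_0,p_0)\le C\delta/K_0 .
\]

In $B_{2r_0}(p_0)$, the normal of $\G(t_0)$ thus differs by at most $C\delta/K_0$ from the upward normal of the graph of $a$. The last component of the latter is $1/K_0$. For small $\delta_1$, the last component of $\nu_{\G(t_0)}$ is therefore at least $1/(2K_0)$ in this ball, and so is that of the vector $e$ of the chart. As $x_0$ varies, these balls cover $\G(t_0)$. Hence an upward vertical line can only cross $\G(t_0)$ transversally, from $\Omega^-$ to $\Omega^+$, and so it meets $\G(t_0)$ at most once. The vertical line through $p_0$ does meet it, at a distance of at most $CK_0Er_0\le C\delta r_0$ from $p_0$. Thus $\G(t_0)$ is the graph of a function $f(t_0)$, and $f$ is analytic by the implicit function theorem. We record that, at the point $(t_0,x_0)$,
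\begin{equation}\label{fest}
|f-f_0|\le CK_0Er_0,\qquad|\nabla f-\nabla a|\le C\delta K_0,\qquad|\nabla^2f|\le CK_0^3E/r_0 .
\end{equation}
The first of these estimates completes the proof.
\end{proof}

\subsection{The proof of Theorem~\ref{MT3}}
For $n=1$ let
\[
\|g\|_*^2:=\int_0^\infty\!\!\int_\R g(x,\ell)^2\,\frac{{\rm d}x\,{\rm d}\ell}{\ell^2}.
\]
If $f\in L_2(\R)$ is continuous, then (cf.\ \cite{Do85})
\begin{equation}\label{Dor}
c\|f\|_{\dot H^{3/2}}\le\|b_f\|_*\le C\|f\|_{\dot H^{3/2}}.
\end{equation}
Indeed, the first inequality follows from $|f(x+\ell)-2f(x)+f(x-\ell)|\le4\ell b_f(x,\ell)$ and Plancherel's theorem. The second follows from Fubini's theorem and
\[
b_f(x,\ell)^2\le C\ell^{-2}\iint_{(x-\ell,x+\ell)^2}|f'(y)-f'(z)|^2\,{\rm d}y\,{\rm d}z .
\]
This inequality also shows that $b_f\le C\|f\|_{\dot H^{3/2}}$, and that $b_f(x,\ell)\to0$ as $\ell\to0$, uniformly for $x\in\R$ and for $f$ in compact subsets of $H^{3/2}(\R)$. The analogous facts for ${\rm BUC}^1(\R^n)$, with $\|\nabla f\|_\infty$ in place of $\|f\|_{\dot H^{3/2}}$, are obvious.

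\begin{proof}[Proof of Theorem~\ref{MT3}]
If $f\in{\rm C}([0,T],X)$, the graphs of the $f(t)$ are uniformly flat at small scales. Uniqueness thus follows from Theorem~\ref{MT1}~(ii). Each element of $X$ has a bounded neighborhood $U$ on which Theorem~\ref{MT2} applies with the same $R$ and $M$, and hence on a common time interval $[0,T]$. For small data we may take $R=\infty$ and any $T$. We show that $[(t,f_0)\mapsto f(t)]$ is a continuous map from $[0,T]\times U$ to $X$. The assertions on maximal solutions and on the semiflow then follow by the usual continuation argument.

From now on constants may depend on $U$. Let $(t_k,f_0^k)\to(t,f_0)$ in $[0,T]\times U$, and let $f^k$ and $f$ be the corresponding solutions. By Theorem~\ref{MT1}~(iii), the graphs of $f^k(t_k)$ converge to that of $f(t)$ with respect to $d$. In particular $f^k(t_k)\to f(t)$ locally uniformly.

\medskip\noindent{\em Step 1: The space ${\rm BUC}^1(\R^n)$.}
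Here $K_0\le C$, so \eqref{fest} gives $|\nabla f^k|\le C$ and $|\nabla^2f^k|\le C/r$. The convergence $f^k(t_k)\to f(t)$ is therefore uniform, and for $t>0$ it holds in ${\rm BUC}^1(\R^n)$ by interpolation. Let $t=0$. After decreasing $R$, Theorem~\ref{MT2} applies to all $f_0^k$ with an arbitrarily small $\delta$. Moreover, $\nabla a_{x,\ell}-\nabla f_0^k(x)\to0$ as $\ell\to0$, uniformly in $x$ and $k$. So \eqref{fest} yields $f^k(t_k)-f_0^k\to0$ in ${\rm BUC}^1(\R^n)$.

\medskip
In the remaining steps $X=H^{3/2}(\R)$. Then $b\le C$ at all scales, so \eqref{slow} holds without any restriction on $D$. Moreover $\beta(q,\ell)\le C\|f_0\|_\infty/\ell$, so the second part of Lemma~\ref{L:pt} is available.

\medskip\noindent{\em Step 2: Steep parts are flatter.}
Given $x\in\R$ and $t\in(0,T]$, we set
\[
q:=(x,f_0(x)),\qquad K:=K(x,40r),\qquad\ell=\ell_t(x):=r/K .
\]
Thus $\ell$ is the horizontal extent of a piece of $\G_0$ of diameter about $r$. We claim that
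\begin{equation}\label{K2}
\beta(q,20r)\le C\,b(x,C\ell)/K^2 .
\end{equation}
By \eqref{slow} we have $|K(x,s)-K|\le C(1+\log K)$ for $\ell\le s\le40r$. Hence $K(x,s)$ is comparable to $K$ for these $s$. Next, the slope of the chord over $[x,y]$ differs by at most $C$ from that of $a_{x,|y-x|}$, so that
\begin{equation}\label{chord}
|(y,f_0(y))-q|\geq cK(x,|y-x|)\,|y-x| .
\end{equation}
It follows that $\G_0\cap B_{40r}(q)$ lies over $\{|y-x|\le C\ell\}$. It is therefore contained in a slab around a line through $q$ of width $C\ell\, b(x,C\ell)/K=Cr\,b(x,C\ell)/K^2$. If this width exceeds $r$, then \eqref{K2} is trivial. Otherwise the two components of $B_{40r}(q)$ outside the slab lie in different phases, because $\beta(q,40r)$ is small, and \eqref{K2} follows from \eqref{slab}.

\medskip\noindent{\em Step 3: An envelope.}
Adapting the idea of frequency envelopes \cite{Ta01}, we define, with $D$ as in \eqref{slow},
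\[
\omega(x_0,\ell_0)=\omega[f_0](x_0,\ell_0):=\sup_{x\in\R,\ \ell>0}b(x,\ell)\,W,\qquad W:=\Big(\frac\ell D\Big)^{1/16}\Big(\frac{\ell_0}D\Big)^{9/16}.
\]
The map $[f_0\mapsto\omega[f_0]]$ is subadditive and $b\le C\omega$. The form of $W$ implies that
\begin{equation}\label{om1}
\omega(x,\ell')\le C\max\{\ell/\ell',\ell'/\ell\}\,\omega(x_0,\ell)\qquad\text{if }|x-x_0|\le\max\{\ell,\ell'\}.
\end{equation}
We have $b(x,\ell)\le3b(x',\ell')$ whenever $|x'-x|\le\ell$ and $2\ell\le\ell'\le3\ell$. Hence $\omega(x_0,\ell_0)^2\le C\iint b^2W^2\ell^{-2}\,{\rm d}x\,{\rm d}\ell$. Furthermore,
\[
\int_0^\infty\!\!\int_\R W^2\,\frac{{\rm d}x_0\,{\rm d}\ell_0}{\ell_0^2}=C\int_0^\infty\frac{\ell^{1/8}\,{\rm d}\ell_0}{\ell_0^{7/8}(\ell+\ell_0)^{1/4}}=C .
\]
Together with \eqref{Dor} and \eqref{om1} this gives, for all $s>0$,
\begin{equation}\label{om2}
\|\omega\|_*+s^{-1/2}\|\omega(\cdot,s)\|_2\le C\|f_0\|_{\dot H^{3/2}} .
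\end{equation}

We now estimate the supremum in Lemma~\ref{L:pt}. Let $q,K,\ell$ belong to $(t,x)$ and $p_0,K_0,\ell_0$ to $(t_0,x_0)$ as in Step 2, where $r\le r_0$. Set $\mathcal D:=r_0+|q-p_0|$. By Step 2 and \eqref{slow}, both $K/K_0$ and $K_0/K$ are at most $C\Lambda$. We have $\mathcal D\geq r_0=K_0\ell_0$ and $\mathcal D\geq r=K\ell$. If $|x-x_0|\geq\ell_0$, then also $\mathcal D\geq cK_0|x-x_0|/\Lambda$ by \eqref{slow} and \eqref{chord}. Hence $\mathcal D\geq cK_0D/\Lambda$, and \eqref{K2} yields
\begin{align*}
\Big(\frac r{r_0}\Big)^{1/2}\Big(\frac{r_0}{\mathcal D}\Big)^{3/4}\beta(q,20r)
&\le\Big(\frac r{\mathcal D}\Big)^{1/8}\Big(\frac{r_0}{\mathcal D}\Big)^{5/8}\beta(q,20r)\\
&\le C\Lambda^3\Big(\frac\ell D\Big)^{1/8}\Big(\frac{\ell_0}D\Big)^{5/8}\frac{b(x,C\ell)}{K_0^2}.
\end{align*}
Since $\Lambda^3\le C(D^2/(\ell\ell_0))^{1/16}$, we obtain $E(t_0,p_0)\le C\omega(x_0,\ell_0)/K_0^2$. When this is inserted in \eqref{fest}, all powers of $K_0$ cancel:
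\begin{equation}\label{key}
\frac{|f(t,x)-f_0(x)|}{\ell_t(x)}+\ell_t(x)\,|\p_x^2f(t,x)|\le C\omega(x,\ell_t(x)),\qquad x\in\R,\ 0<t\le T.
\end{equation}

\medskip\noindent{\em Step 4: Continuity in $H^{3/2}(\R)$.}
We claim that, for all $t\in[0,T]$,
\begin{equation}\label{dom}
b_{f(t)}\le C\omega,\qquad|f(t)-f_0|\le CT^{1/3}\omega(\cdot,T^{1/3}).
\end{equation}
The second bound follows from \eqref{key} and \eqref{om1}, as $\ell_t\le T^{1/3}$. For the first, fix $(x_0,\ell)$. By \eqref{slow}, $\ell_t(x)$ and $\ell_t(x_0)$ are comparable if $|x-x_0|\le r$.

If $\ell\le\ell_t(x_0)$, then Taylor's formula, \eqref{key}, and \eqref{om1} give
\[
b_{f(t)}(x_0,\ell)\le\ell\sup_{B_\ell(x_0)}|\p_x^2f(t)|\le C\omega(x_0,\ell).
\]
If $\ell>\ell_t(x_0)$, then $\ell_t(x)\le C\ell$ on $B_\ell(x_0)$. Indeed, either $|x-x_0|\le r$ or $\ell_t(x)\le r\le\ell$. So \eqref{key} and \eqref{om1} give $|f(t)-f_0|\le C\ell\omega(x_0,\ell)$ on $B_\ell(x_0)$. Together with $b\le C\omega$ this proves \eqref{dom}.

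By \eqref{Dor}, \eqref{om2}, and \eqref{dom}, we have $f(t)\in H^{3/2}(\R)$. The functions $b_{f^k(t_k)-f(t)}$ tend to zero pointwise and are bounded by $C\omega[f_0]+C\omega[f_0^k-f_0]$. The first of these majorants has finite $\|\cdot\|_*$-norm, and the norm of the second tends to zero. Dominated convergence and \eqref{Dor} yield $\|f^k(t_k)-f(t)\|_{\dot H^{3/2}}\to0$. Convergence in $L_2(\R)$ follows in the same way from the second bound in \eqref{dom}.

\medskip\noindent{\em Step 5: Smoothing in Sobolev spaces.}
For $t\geq\tau>0$ the function $K(\cdot,40r)$ is bounded, so $\ell_t$ is bounded away from zero. By \eqref{om1}--\eqref{key}, $f$ is bounded in $H^2(\R)$ on $[\tau,T]$, and hence continuous in $H^{7/4}(\R)$. The solutions of \cite[Theorem 1.1]{EMM} with data $f(s)$, $s\in[\tau,T]$, thus exist on a common time interval. By uniqueness they coincide with $f(s+\cdot)$. It follows that $f\in{\rm C}^\infty((0,T],H^k(\R))$ for all $k$.
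\end{proof}

\subsection{Lipschitz graphs may turn over}

\begin{proof}[Proof of Proposition~\ref{P:W}]
For small $\e>0$, let $f_\e$ be the global solution with datum $\e|x|$ given by Theorem~\ref{MT2}. It is even in $x$ and self-similar by uniqueness, and it is $C\e$-regular. Hence $g_\e:=f_\e/\e$ satisfies $|g_\e-|x||\le Cr$ and $\|\p_xg_\e\|_{7/2}\le C$. The potentials divided by $\e$ are bounded by $C/r$.

By the Schauder estimates and the Arzel\`a-Ascoli theorem, $g_\e$ converges along a sequence $\e\to0$, locally uniformly together with its first spatial derivatives, to a solution $g$ of $\p_tg=2|D|\p_x^2g$. Let $k_t$ be the kernel of $e^{-t\bA}$. Then $g-k_t*|x|$ belongs to $\bE_0(1)$ and is annihilated by $\p_t+\bA$. By Lemma~\ref{L:A1} it vanishes. Consequently,
\[
\p_xg(1,x)=1-2m(x),\qquad m(x):=\int_x^\infty k_1(y)\,{\rm d}y .
\]
We have $m(0)=1/2$ and
\[
\int_0^\infty xm(x)\,{\rm d}x=\frac14\int_\R y^2k_1(y)\,{\rm d}y=0,
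\]
because the second derivative of $e^{-2|\xi|^3}$ vanishes at $\xi=0$. So $m(x_1)<0$ for some $x_1>0$, and we may fix a small $\e$ with $\p_xf_\e(1,x_1)>\e$.

We rotate the solution counterclockwise by an angle $\alpha\in(0,\pi/2)$ with
\[
\alpha+\arctan\e<\pi/2<\alpha+\arctan\p_xf_\e(1,x_1).
\]
The rotated datum is the graph of a function $a_1x+a_2|x|$. At time $1$, the last component of the normal is negative at the point corresponding to $x_1$. Hence some vertical line contains a point of $\Omega^+(1)$ below a point of $\Omega^-(1)$. By self-similarity the same is true at every time $t>0$.

This property is stable under perturbations which are small with respect to $d$. By Theorem~\ref{MT1}~(iii), it therefore holds at time $1$ for the solution starting from the rotated graph of $\e(x^2+\eta^2)^{1/2}$, if $\eta>0$ is small. This datum is a smooth graph with slope at most $|a_1|+|a_2|$, and scaling moves the time $1$ to $\tau$.
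\end{proof}

\appendix
\section{Some properties of the operator $\bA$}

We collect two standard facts about the flat problem. Let $\bE_0(\gamma)$ and $\bF_0(\gamma)$ be the spaces of continuously differentiable, respectively continuous, functions on $(0,T]\times\R^n$ for which the norms of Section~\ref{Sec:3}, with $\Sigma_t=\R^n$ and $\mu=1$, are finite.

\begin{lemma}\label{L:A1}
For $\gamma\in\{1/2,1\}$, the operator $\p_t+\bA:\bE_0(\gamma)\to\bF_0(\gamma)$ is an isomorphism. Its inverse is
\[
Sg(t):=\int_0^te^{-(t-s)\bA}g(s)\,{\rm d}s,
\]
and the norm of $S$ is bounded independently of $T$.
\end{lemma}
\begin{proof}
The kernel of $e^{-t\bA}$ is $k_t=r^{-n}k_1(\cdot/r)$, where $|\nabla^jk_1(y)|\le C(1+|y|)^{-n-3}$. If $w\in\bE_0(\gamma)$ and $(\p_t+\bA)w=0$, then $w(t)=e^{-(t-s)\bA}w(s)\to0$ as $s\to0$. This proves injectivity.

Let $\|g\|_{\bF_0(\gamma)}\le1$. By scaling it suffices to estimate $Sg(1)$. The integral over $(0,1/2)$ is bounded in ${\rm C}^{9/2}$ by $C\int_0^{1/2}s^{\gamma/3-1}\,{\rm d}s\le C$. The integral over $(1/2,1)$ is bounded in $L_\infty$. For the Littlewood-Paley projections $P_j$, $j\geq1$, and $s\in(1/2,1)$ we have
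\[
\|P_je^{-(1-s)\bA}g(s)\|_\infty\le Ce^{-c(1-s)8^j}2^{-3j/2}.
\]
The integral of the right side is at most $C2^{-9j/2}$. Hence $Sg(1)$ is bounded in $B^{9/2}_{\infty,\infty}={\rm C}^{9/2}$. Finally, $\p_tSg=g-\bA Sg$, and $\bA:{\rm C}^{9/2}\to{\rm C}^{3/2}$ is bounded.
\end{proof}

\begin{lemma}\label{L:A2}
If $0\le\pi\le1$ and $\|\nabla^j\pi\|_\infty\le\e\le1$ for $1\le j\le6$, then
\[
\|[\bA,\pi]w\|_{{\rm C}^{3/2}}\le C\e^{1/2}\|w\|_{{\rm C}^{9/2}}.
\]
\end{lemma}
\begin{proof}
We have $[\bA,\pi]=-2|D|[\Delta,\pi]-2[|D|,\pi]\Delta$, and the first term is clearly bounded as claimed. For the second we use
\[
[|D|,\pi]\varphi(y)=c_n\,{\rm PV}\!\int_{\R^n}\frac{(\pi(y)-\pi(y-z))\varphi(y-z)}{|z|^{n+1}}\,{\rm d}z .
\]
For $|z|<1$ we subtract the odd term $\varphi(y)\,z\cdot\nabla\pi(y)$ from the numerator. For $|z|\geq1$ we use that $|\pi(y)-\pi(y-z)|\le(\e|z|)^{1/2}$. This gives $\|[|D|,\pi]\varphi\|_\infty\le C\e^{1/2}\|\varphi\|_{{\rm C}^1}$, and the same bound holds with $\pi$ replaced by its derivatives of first or second order. The commutator is bilinear and translation invariant. Leibniz' rule for derivatives and differences therefore yields $\|[|D|,\pi]\varphi\|_{{\rm C}^{3/2}}\le C\e^{1/2}\|\varphi\|_{{\rm C}^{5/2}}$.
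\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW21}
{\sc H.~Abels, M.~Rauchecker, and M.~Wilke}, {\em Well-posedness and qualitative behaviour of the Mullins-Sekerka problem with ninety-degree angle boundary contact}, Math. Ann., 381 (2021), pp.~363--403.

\bibitem{AN23}
{\sc T.~Alazard and Q.-H. Nguyen}, {\em Endpoint Sobolev theory for the Muskat equation}, Comm. Math. Phys., 397 (2023), pp.~1043--1102.

\bibitem{An90}
{\sc S.~B. Angenent}, {\em Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A, 115 (1990), pp.~91--107.

\bibitem{CHN1}
{\sc K.~Chen, R.~Hu, and Q.-H. Nguyen}, {\em Schauder-type estimates and well-posedness for nonlocal quasilinear evolution equations in fluid dynamics}, arXiv:2604.10682, 2026.

\bibitem{CHN2}
{\sc K.~Chen, R.~Hu, and Q.-H. Nguyen}, {\em Schauder-type estimates and log-critical well-posedness for the two-phase Muskat problem with surface tension}, arXiv:2606.12388, 2026.

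\bibitem{CHY96}
{\sc X.~Chen, J.~Hong, and F.~Yi}, {\em Existence, uniqueness, and regularity of classical solutions of the Mullins-Sekerka problem}, Comm. Partial Differential Equations, 21 (1996), pp.~1705--1727.

\bibitem{COW19}
{\sc O.~Chugreeva, F.~Otto, and M.~G. Westdickenberg}, {\em Relaxation to a planar interface in the Mullins-Sekerka problem}, Interfaces Free Bound., 21 (2019), pp.~21--40.

\bibitem{Do85}
{\sc J.~R. Dorronsoro}, {\em Mean oscillation and Besov spaces}, Canad. Math. Bull., 28 (1985), pp.~474--480.

\bibitem{EM01}
{\sc C.~M. Elliott and S.~Maier-Paape}, {\em Losing a graph with surface diffusion}, Hokkaido Math. J., 30 (2001), pp.~297--305.

\bibitem{EMM}
{\sc J.~Escher, A.-V. Matioc, and B.-V. Matioc}, {\em The Mullins-Sekerka problem via the method of potentials}, Math. Nachr., 297 (2024); arXiv:2308.06083.

\bibitem{ES98}
{\sc J.~Escher and G.~Simonett}, {\em A center manifold analysis for the Mullins-Sekerka model}, J. Differential Equations, 143 (1998), pp.~267--292.

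\bibitem{GT}
{\sc D.~Gilbarg and N.~S. Trudinger}, {\em Elliptic Partial Differential Equations of Second Order}, Springer, Berlin, 2001.

\bibitem{He17}
{\sc O.~Hershkovits}, {\em Mean curvature flow of Reifenberg sets}, Geom. Topol., 21 (2017), pp.~441--484.

\bibitem{KL12}
{\sc H.~Koch and T.~Lamm}, {\em Geometric flows with rough initial data}, Asian J. Math., 16 (2012), pp.~209--235.

\bibitem{Ng20}
{\sc H.~Q. Nguyen}, {\em On well-posedness of the Muskat problem with surface tension}, Adv. Math., 374 (2020), 107344.

\bibitem{OSW}
{\sc F.~Otto, R.~Schubert, and M.~G. Westdickenberg}, {\em Convergence to the planar interface for a nonlocal free-boundary evolution}, arXiv:2309.14215, 2023.

\bibitem{PS16}
{\sc J.~Pr\"uss and G.~Simonett}, {\em Moving Interfaces and Quasilinear Parabolic Evolution Equations}, Birkh\"auser, Cham, 2016.

\bibitem{SWW}
{\sc W.~Shi, M.~G. Westdickenberg, and M.~Westdickenberg}, {\em Sharp convergence to the half-space for Mullins-Sekerka in the plane}, arXiv:2511.23270, 2025.

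\bibitem{Ta01}
{\sc T.~Tao}, {\em Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Internat. Math. Res. Notices, (2001), pp.~299--328.

\bibitem{WY}
{\sc L.~Wan and J.~Yang}, {\em Self-similar solutions of the three-dimensional Muskat problem with surface tension}, arXiv:2608.00430, 2026.

\end{thebibliography}
\end{document}
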